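\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\I}{\sqrt{-1}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\pl}{\partial}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}

\title[HYM connections on collapsing $K3$ surfaces]{Smooth convergence of Hermitian-Yang-Mills connections on collapsing elliptic $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\to\PP^1$ be any elliptic $K3$ surface, with Ricci-flat metrics collapsing the fibers, and let $\Xi_i$ be any corresponding sequence of Hermitian-Yang-Mills connections on an $SU(n)$ bundle. We prove that along a subsequence, away from the singular fibers and at most $2nc_2$ others, the curvature is bounded and $\Xi_i$ converges smoothly to a fiberwise flat connection. This is Fukaya's conjecture for such connections, with no assumption on the spectral covers. The limit is described by solutions of Hitchin's equations. For a fixed holomorphic bundle, we show that the restrictions to a smooth fiber converge to a flat connection exactly when the bundle is semi-stable there, and we find the limit and sharp rates.
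\end{abstract}

\maketitle

\section{Introduction}

This paper concerns Hermitian-Yang-Mills (HYM) connections on an elliptic $K3$ surface whose Ricci-flat metrics shrink the fibers to points. The metrics themselves are well understood \cite{GW,To,GTZ,HT}. For connections, the guiding statement is a conjecture of Fukaya \cite[Conjecture 5.5]{Fuk}, which comes from mirror symmetry. As recalled in \cite{DJ}, it predicts that outside a subset of the base of real codimension at least two, the curvature stays bounded and the connections become flat along the fibers. We prove this for every sequence of HYM $SU(n)$ connections on every elliptic $K3$ surface.

Let $\pi:X\to\PP^1$ be an elliptic $K3$ surface. It need not be projective or have a section, and its singular fibers are arbitrary. Write $Z_\pi$ for the set of critical values and $E_x=\pi^{-1}(x)$. Fix K\"ahler forms $\omega_{\PP^1}$ and $\omega_X$, the latter giving the fibers area one, and let $\omega_t$ be the Ricci-flat metric in $[\pi^*\omega_{\PP^1}+t^2\omega_X]$. Fix a smooth $SU(n)$ bundle with second Chern number $c_2$. Given $t_i\to0$, let $\Xi_i$ be connections on it with
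\[
F_{\Xi_i}\wedge\omega_{t_i}=0,\qquad F_{\Xi_i}^{0,2}=0 .
\]
Equivalently, $\Xi_i$ is anti-self-dual. It defines a holomorphic bundle $V_i$, which may vary with $i$.

On a smooth fiber $E=\C/(\Z+\tau\Z)$ use the coordinate $z=y^1+\tau y^2$, and for a matrix $Q$ put
\begin{equation}\label{AQ}
A(Q)=\frac{\pi}{\im\tau}\left(Q^*\vartheta-Q\,\bar\vartheta\right),\qquad \vartheta=dy^1+\tau\,dy^2 .
\end{equation}
For $q\in\C$, the connection $d+A(q)$ is the flat unitary connection on $\cO_E(q-0)$. If a holomorphic $SU(n)$ bundle $V$ is semi-stable on $E_x$, its Jordan-H\"older factors there are $\cO(q_1-0),\dots,\cO(q_n-0)$. We call the $q_j$ the \emph{spectral points}. Let $m(x)$ be the number of ordered pairs $(j,l)$ with $q_j=q_l$ in $E_x$, and let $m_0$ be the least value of $m$. Define
\[
Z(V)=\{x\notin Z_\pi:\ V|_{E_x}\text{ is unstable, or }m(x)>m_0\}.
\]
Thus $Z(V)$ consists of the unstable fibers and the fibers where generically distinct spectral points collide. Our main result is the following.

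\begin{thm}\label{main}
For large $i$, the bundle $V_i$ is semi-stable on the generic fiber, and $Z(V_i)$ has at most $2nc_2$ points. Pass to a subsequence along which the sets $Z(V_i)$ converge, and let $Z$ be the union of their limit with $Z_\pi$.
\begin{enumerate}
\item Over each compact subset of $\PP^1\setminus Z$, with norms taken in the fixed metric $\omega_X$,
\[
|\nabla^kF_{\Xi_i}|\le C_k\quad(k\ge0),\qquad \big|F_{\Xi_i|_{E_x}}\big|\le Ct_i^2 .
\]
\item Along a further subsequence and modulo unitary gauge, $\Xi_i$ converges smoothly on compact subsets of $X\setminus\pi^{-1}(Z)$. The limit $\Xi_\infty$ is flat on every fiber, and its spectral points are the limits of those of $V_i$.
\item Over a small disc about any point of $\PP^1\setminus Z$, with a suitable holomorphic coordinate $w$, the limit is gauge equivalent to
\[
\bigoplus_\alpha\big(d+B_\alpha+A(q_\alpha)\,\mathrm{Id}\big).
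\]
Here $q_\alpha(w)$ is a holomorphic function, and $B_\alpha$ is a unitary connection on the disc which, together with a Higgs field $\theta_\alpha\,dw$, solves Hitchin's equations. In particular $B_\alpha$ is flat when it has rank one.
\end{enumerate}
\end{thm}

The Higgs fields are really present. For the tangent bundle of a non-isotrivial $X$ the connection $B_\alpha$ is not flat (Example \ref{tangent}). Also, the HYM equation cannot be weakened to the Yang-Mills equation, even if the energy tends to zero (Example \ref{YM}).

When the holomorphic bundle is fixed, the set $Z=Z_\pi\cup Z(V)$ does not depend on the sequence. In this case we can say what happens on every smooth fiber, without passing to a subsequence.

\begin{thm}\label{fixed}
Suppose $V_i\cong V$ for all $i$, and let $E=E_x$ be a smooth fiber.
\begin{enumerate}
\item If $V|_E$ is unstable, no subsequence of $\Xi_i|_E$ converges smoothly modulo gauge to a flat connection.
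\item Suppose $V|_E$ is semi-stable, with spectral points $q_1,\dots,q_n$ of largest multiplicity $\nu$. Let $A_0=d+A({\rm diag}\{q_1,\dots,q_n\})$. There are unitary gauge transformations $u_i$ with
\[
\|u_i^*(\Xi_i|_E)-A_0\|_{C^k(E)}\le C_kt_i^{\gamma},\qquad \|F_{\Xi_i|_E}\|_{C^0(E)}\le Ct_i^{2\gamma},
\]
where $\gamma=1/(\nu+1)$. If $x\notin Z(V)$ one can take $\gamma=1$. If $\nu=1$ one can take any $\gamma>0$.
\item If $\nu\ge2$ and the spectral cover is smooth at a spectral point of multiplicity $\nu$, then $\|F_{\Xi_i|_E}\|_{C^0}\ge ct_i^{2/(\nu+1)}$ for large $i$. Moreover $|F_{\Xi_i}|_{\omega_X}\to\infty$ along $E$.
\end{enumerate}
\end{thm}

So the exponent $1/(\nu+1)$ is attained at every branch point of a smooth spectral cover, and such points cannot be dropped from $Z$. The exponent $\gamma=1$ is attained in Example \ref{tangent}.

We now compare these statements with earlier work. Datar-Jacob \cite{DJ} treat a fixed bundle. They prove subsequential convergence on the fibers outside a finite set that depends on the sequence, and they identify the limit when the spectral points are distinct. Datar-Jacob-Zhang \cite{DJZ} allow $V_i$ to vary, and obtain a $C^0$ curvature bound and $L^p_1$ convergence away from finitely many fibers. They assume that $X$ is projective with a section and has only fibers of type $I_1$ and $II$. They also impose non-degeneracy conditions: the $V_i$ are regular on the generic fiber, and the limit of the spectral covers is reduced apart from its vertical components. Theorem \ref{main} removes all of these hypotheses and gives smooth convergence. Products of two elliptic curves were studied by Nishinou \cite{Ni}, Fu \cite{Fu} and Fu-Zhang \cite{FZ}. For rank two bundles built from a smooth double cover, the last paper gives a global, exponentially accurate approximation, which is finer than our results in that flat setting. We do not treat Fukaya's conjecture in higher dimensions, or the behavior on the singular fibers.

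The proof has three parts. First, near any semi-stable fiber, $\Xi_i$ agrees to all orders in $t_i$ with a torus-invariant connection, which is the same as a solution of Hitchin's equations with a large Higgs field. On the end of a flat $T^2\times\C$, approximations of this kind are due to Biquard-Jardim \cite{BJ} and Mochizuki \cite{Mo1}, and we use the same holomorphic normal form as \cite{Mo1}. Our argument needs small curvature only over a thin annulus, so it also rules out bubbling. Second, we prove a compactness theorem for Hitchin's equations in which the eigenvalues may collide at several different rates. It is built from Simpson's main estimate \cite{Si} and Mochizuki's asymptotic orthogonality \cite{Mo2}, both of which we reprove in the form needed. Third, that compactness theorem requires a Harnack inequality for the differences of the eigenvalues. We derive it from a global degree bound for the spectral cover of $\End V_i$.

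Section \ref{semiflat} describes the local model for the metrics, and Section \ref{bundles} contains the results on spectral covers. Hitchin's equations are treated in Section \ref{hitchin}, and the approximation by invariant connections in Section \ref{bubbling}. Section \ref{convergence} completes the proofs and gives the examples.

\section{Semi-flat K\"ahler metrics}\label{semiflat}

In this section we compare $\omega_t$ with a semi-flat metric and write down its invariant HYM connections. A family of tensors is $O(t^\infty)$ if it and each of its derivatives is bounded by $C_Nt^N$ for every $N$. Derivatives of bundle-valued tensors are covariant.

Normalize the holomorphic two-form $\Omega$ so that $\omega_t^2=\frac12a_tt^2\,\Omega\wedge\bar\Omega$ with constants $a_t\to1$. Let $D$ be a small disc about a point $x\notin Z_\pi$. A local section identifies $X_D=\pi^{-1}(D)$ with $(D\times\C)/\Lambda$, where $\Lambda_w=\Z+\tau(w)\Z$. We choose the coordinate $w$, centered at $x$, so that $\Omega=dw\wedge dz$. Writing $z=y^1+\tau(w)y^2$ identifies $X_D$ with $D\times\mathbb R^2/\Z^2$, and the translations in $y$ are biholomorphic. The semi-flat metric is
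\[
\hat\omega_t=a_t\im\tau\,\tfrac{\I}{2}\,dw\wedge d\bar w+t^2dy^1\wedge dy^2 .
\]

Estimates of the following type appear in \cite{GW} and in the appendix of \cite{DJZ}. We include a proof that covers all elliptic $K3$ surfaces.

\begin{prop}\label{metric}
For a suitable local section, and after shrinking $D$, we have $\omega_t=\hat\omega_t+O(t^\infty)$ on $X_D$.
\end{prop}

\begin{proof}
By \cite{To} (see also \cite[Lemma 4.1]{GTZ}), $\omega_t$ is uniformly equivalent to $\pi^*\omega_{\PP^1}+t^2\omega_X$ on $X_D$. Pull back to $D\times\C$, and put $\eta=ty$ and $\zeta=tz=\eta^1+\tau\eta^2$. On $\{|\eta|<2\}$, in the holomorphic coordinates $(w,\zeta)$, the metric $\omega_t$ is uniformly equivalent to the Euclidean metric and has constant determinant. The interior estimates of Calabi and Evans-Krylov bound all its derivatives on smaller sets, as in \cite{GTZ,HT}.

The change of variables $(w,\eta)\mapsto(w,\zeta)$ does not depend on $t$. So the coefficients of $\omega_t$ in the coordinates $(w,\eta)$ are bounded in every $C^k$, and they are $t\Z^2$-periodic in $\eta$. A $t\Z^2$-periodic function $f$ of mean zero satisfies $\sup|f|\le(Ct)^N\sup|\pl_\eta^Nf|$. Hence $\omega_t=\omega_t^{\rm av}+O(t^\infty)$, where av denotes the average over translations in $y$.

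Averaging commutes with $\pl\bar\pl$, so $\omega_t^{\rm av}-t^2\omega_X^{\rm av}$ is pulled back from $D$. The form $\omega_X^{\rm av}$ is closed and invariant, with fiber integral one. So there are real functions $f_1,f_2$ on $D$ such that, modulo forms on $D$,
\[
\omega_X^{\rm av}\equiv dy^1\wedge dy^2+df_1\wedge dy^1+df_2\wedge dy^2\equiv d(y^1+f_2)\wedge d(y^2-f_1).
\]
The last form has type $(1,1)$, so its kernel is a complex line field. Therefore $\{y^1+f_2=y^2-f_1=0\}$ is a holomorphic section, and we take it as the origin. Then $\omega^{\rm av}_t=\pi^*\chi_t+t^2dy^1\wedge dy^2$ for a form $\chi_t$ on $D$. The equation $\omega_t^2=\frac12a_tt^2\Omega\wedge\bar\Omega$ now gives $\chi_t=a_t\im\tau\frac{\I}2dw\wedge d\bar w+O(t^\infty)$.
\end{proof}

In particular, $t^{-2}\omega_t$ has uniformly bounded geometry on $X_D$.

From now on $\pl_w$ and $\pl_{\bar w}$ are taken at fixed $y$. The vector fields
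\[
\pl_{\bar w}\qquad\text{and}\qquad Y=\frac1{2\pi\I}\left(\frac\pl{\pl y^2}-\tau\frac\pl{\pl y^1}\right)
\]
commute and span $T^{0,1}X_D$. On a fiber, the characters $e^{2\pi\I(k_1y^1+k_2y^2)}$ are eigenfunctions of $Y$, with eigenvalues $k_2-\tau k_1\in\Lambda_w$.

A holomorphic matrix function $\Phi(w)$ defines a holomorphic structure on $X_D\times\C^n$ by
\begin{equation}\label{normalform}
\nabla_{\bar w}=\pl_{\bar w},\qquad \nabla_Y=Y+\Phi(w).
\end{equation}
Translations in $y$ act holomorphically on this bundle, and its spectral points are the eigenvalues of $\Phi$. Let $h=h(w)$ be an invariant Hermitian metric, and let $d+B$ be its Chern connection on $D\times\C^n$. The Chern connection on $X_D$ is then $d+B+A(\Phi)$, with $A$ as in \eqref{AQ}. Indeed $A(\Phi)(Y)=\Phi$ and $A(\Phi)(\bar Y)=-\Phi^*$. Its curvature has components
\begin{equation}\label{components}
\begin{gathered}
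F(\pl_w,\pl_{\bar w})=F_h:=[\nabla_w,\nabla_{\bar w}],\qquad F(\bar Y,Y)=[\Phi,\Phi^*],\\
F(\pl_w,Y)=\nabla_w\Phi+O(|\Phi|).
\end{gathered}
\end{equation}
The fields $\pl_w$ and $\bar Y$ are $\hat\omega_t$-orthogonal, and $\hat\omega_t(\bar Y,Y)=\frac{t^2}{\pi^2a_t}\hat\omega_t(\pl_w,\pl_{\bar w})$. So $h$ is HYM for $\hat\omega_t$ if and only if
\begin{equation}\label{hitchineq}
F_h+[\theta,\theta^*]=0,\qquad\text{where}\quad\theta=\Phi/\epsilon,\quad \epsilon=\frac t{\pi\sqrt{a_t}} .
\end{equation}
Together with $\nabla_{\bar w}\theta=0$, these are Hitchin's equations \cite{Hi} for the Higgs field $\theta\,dw$.

\section{Holomorphic bundles and spectral covers}\label{bundles}

Here we bound the degree of the spectral cover, deduce the Harnack inequality, and put $V$ in the form \eqref{normalform}.

We recall Kodaira's description of the Jacobian fibration (see \cite[V.9]{BHPV} and \cite[I.5]{FM}). Let $T$ be the total space of $\mathcal N=R^1\pi_*\cO_X\cong\cO(-2)$. The quotient $T/R^1\pi_*\Z$ is the complement of finitely many points in the Weierstrass model $J\to\PP^1$ of the Jacobian. The surface $J$ is normal and projective, and $J_x={\rm Pic}^0(E_x)$ for $x\notin Z_\pi$. Its zero section $\sigma$ lies in the smooth locus and has $\sigma^2=-2$. If $f$ is the fiber class, the Weierstrass coordinate $\wp$ is a section of $\cO_J(2\sigma+4f)$.

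The next lemma is the determinant construction of the spectral cover \cite{FMW}, arranged so that $X$ needs no section.

\begin{lem}\label{cover}
Let $\cW$ be a holomorphic bundle on $X$ of rank $r$ with $c_1=0$, semi-stable on some smooth fiber. There is an effective Weil divisor $\Sigma(\cW)$ on $J$ with
\[
\Sigma(\cW)\cdot f=r,\qquad\Sigma(\cW)\cdot\sigma=c_2(\cW)-2r,
\]
and with the following property for $x\notin Z_\pi$. If $\cW|_{E_x}$ is unstable, then $\Sigma(\cW)$ contains $J_x$. Otherwise it meets $J_x$ in the spectral points, with their multiplicities.
\end{lem}

\begin{proof}
By the Leray spectral sequence, some $\xi\in H^1(X,\pi^*\mathcal N^{-1})$ maps to $1\in H^0(\PP^1,\mathcal N\otimes\mathcal N^{-1})$. Let $\mu$ be the tautological section of $\mathcal N$ over $T$. Then $\mathcal P=\exp(\mu\xi)$ is a line bundle on $X\times_{\PP^1}T$, trivial over the zero section.

Let $p$ be the projection to $T$. It is proper and flat with one-dimensional fibers, on which $\cW\otimes\mathcal P^{-1}$ has Euler characteristic zero. So $Rp_*(\cW\otimes\mathcal P^{-1})$ is locally represented, compatibly with base change, by a square matrix of holomorphic functions. The determinants define a section of the line bundle $(\det Rp_*(\cW\otimes\mathcal P^{-1}))^{-1}$, as in \cite{KM}. It vanishes exactly where the cohomology of the fiber is nonzero.

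Over an unstable fiber the section vanishes identically, by Riemann-Roch. Over a semi-stable fiber it is the product of the corresponding sections for the Jordan-H\"older factors, each of which has simple zeros at the lifts of one spectral point. In particular the section is not identically zero.

Translation by a local section of $R^1\pi_*\Z$ preserves $\mathcal P$ up to isomorphism. So the zero divisor descends to $T/R^1\pi_*\Z$, and it extends to $J$ by the Remmert-Stein theorem. Finally, its intersection number with $\sigma$ is
\[
-\deg\det R\pi_*\cW=-\chi(X,\cW)=c_2(\cW)-2r.\qedhere
\]
\end{proof}

\begin{cor}\label{count}
If an $SU(n)$ bundle $V$ is semi-stable on some smooth fiber, then $Z(V)$ has at most $2nc_2$ points. Over a disc disjoint from $Z_\pi\cup Z(V)$, the spectral points lift to holomorphic functions $q_1,\dots,q_n$. Any two of these are congruent modulo $\Lambda_w$ either everywhere or nowhere.
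\end{cor}

\begin{proof}
The bundle $\End V$ has spectral points $q_j-q_l$ and second Chern number $2nc_2$. It is unstable on a fiber exactly when $V$ is. Hence $\Sigma(\End V)=m_0\sigma+\Sigma'$, where $\Sigma'$ is effective, does not contain $\sigma$, and passes through $\sigma(x)$ for each $x\in Z(V)$. Since $m_0\le n^2$,
\[
\#Z(V)\le\Sigma'\cdot\sigma=2nc_2-2n^2+2m_0\le2nc_2 .
\]
Away from $Z_\pi\cup Z(V)$, the divisor $\Sigma(V)$ is finite over the base and $m(x)$ is constant. A multiple spectral point cannot split there, since splitting lowers $m$. So it is locally the mean of a cluster of sheets of $\Sigma(V)$, which is holomorphic.
\end{proof}

\begin{prop}\label{harnack}
Let $V_i$ be holomorphic $SU(n)$ bundles with fixed $c_2$, and let $D$ be disjoint from $Z_\pi$ and from every $Z(V_i)$. After shrinking $D$ and passing to a subsequence, the spectral points have holomorphic lifts $q_{i,j}$ converging uniformly to functions $q_j$. The values $q_j(0)$ and $q_l(0)$ are equal whenever they are congruent modulo $\Lambda_0$, and
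\begin{equation}\label{harn}
\sup_D|q_{i,j}-q_{i,l}|\le C\inf_D|q_{i,j}-q_{i,l}|
\end{equation}
for all $i,j,l$.
\end{prop}

\begin{proof}
We use Schottky's theorem: a holomorphic function on a disc that omits $0$ and $1$ is bounded on any smaller disc in terms of a bound for its value at the center.

Choose the lifts with $q_{i,j}(0)$ bounded. Each $q_{i,j}-q_{i,l}$ is either a section of $\Lambda$ or omits $0$ and $1$, so it is locally uniformly bounded. Since $\det V_i$ is trivial, $\sum_lq_{i,l}$ is a section of $\Lambda$ and is also bounded. Hence the $q_{i,j}$ are locally uniformly bounded, and a subsequence converges. Adding fixed sections of $\Lambda$ makes congruent values $q_j(0)$ equal.

If $q_j(0)\ne q_l(0)$, then \eqref{harn} holds on a small disc. Otherwise we shrink $D$ so that $d_i=q_{i,j}-q_{i,l}$ takes values in a small neighborhood of $0$. Then $d_i$ vanishes identically or nowhere, and we may assume the latter. Fix $b\in H^0(\PP^1,\cO(4))$ with no zeros on $\bar D$, and put $G_i(w)=(\wp/b)(w,d_i(w))$. This function is holomorphic, and $|G_i|$ is uniformly comparable to $|d_i|^{-2}$.

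The graph of $d_i$ lies in $\Sigma(\End V_i)$, and the pencil $\{\wp=cb\}$ has no fixed component. So for all but finitely many $c$, the number of solutions of $G_i=c$ is at most
\[
\Sigma(\End V_i)\cdot(2\sigma+4f)=4nc_2=:M.
\]
Choose such a $c$ with $|c|=|G_i(0)|$, and let $g=(G_i/c)^{1/(M+1)}$. Then $|g(0)|=1$, and $g$ omits $0$ and at least one $(M+1)$-th root of unity. Schottky's theorem bounds $g$ and $1/g$ on the half disc, which proves \eqref{harn}.
\end{proof}

Now fix points $p_\alpha\in\C$, finitely many and pairwise incongruent modulo $\Lambda_0$. Choose $\delta>0$ and $D$ so small that, for $w\in\bar D$ and $\lambda\in\Lambda_w$,
\begin{equation}\label{gap}
|p_\alpha-p_\beta-\lambda|>4\delta\qquad\text{unless }\alpha=\beta\text{ and }\lambda=0 .
\end{equation}
We call $V$ \emph{adapted} over $D$ if it is semi-stable on every fiber over $D$, and every spectral point has a lift within distance $\delta$ of some $p_\alpha$.

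\begin{lem}\label{frame}
If $V$ is adapted over $D$, then it has a smooth frame on $X_D$ in which \eqref{normalform} holds, with $\Phi$ holomorphic and with each eigenvalue of $\Phi$ within $\delta$ of some $p_\alpha$. On $E_w$, the constant combinations of this frame form the image $W_w$ of the projection
\[
\Pi_w=\frac1{2\pi\I}\sum_\alpha\oint_{|\mu-p_\alpha|=2\delta}(\mu-\nabla_Y)^{-1}d\mu\qquad\text{on }C^\infty(E_w,V).
\]
\end{lem}

\begin{proof}
By Atiyah's classification \cite{At}, a semi-stable bundle of degree zero on $E_w$ has a frame in which $\nabla_Y$ is $Y$ plus a constant matrix in Jordan form. Multiplying the frame vectors by characters, we place the eigenvalues within $\delta$ of the $p_\alpha$. Fourier expansion and \eqref{gap} show that the contours miss the spectrum of $\nabla_Y$, and that $W_w$ is the span of this frame. So $\dim W_w=n$, and any basis of $W_w$ is a frame over $E_w$.

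The projection $\Pi_w$ is smooth in $w$. It commutes with $\nabla_{\bar w}$, because $[\nabla_{\bar w},\nabla_Y]=0$. Hence the $W_w$ form a holomorphic bundle on $D$, on which $\nabla_Y$ is a holomorphic endomorphism $\Phi$. Any holomorphic frame of this bundle has the required properties.
\end{proof}

\section{Estimates for Hitchin's equations}\label{hitchin}

In this section a \emph{triple} $(W,\theta,h)$ consists of a holomorphic bundle of rank $n$ on a disc, a holomorphic endomorphism, and a Hermitian metric. Its \emph{error} is
\[
e=F_h+[\theta,\theta^*].
\]
Adding a holomorphic scalar to $\theta$ does not change $e$. We allow small errors so that we can argue by induction on the rank. The first lemma is a form of Simpson's estimate \cite{Si}.

\begin{lem}\label{simpson}
Suppose that on a disc of radius $1/R$ the eigenvalues of $\theta$ are bounded by $CR$, and $|\nabla^ke|\le C_kR^{k+2}$ for all $k$. Then on the half disc
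\[
|\nabla^k\theta|\le C_k'R^{k+1},\qquad|\nabla^kF_h|\le C'_kR^{k+2},
\]
with constants depending only on $n$ and the constants in the hypothesis.
\end{lem}

\begin{proof}
By scaling, assume $R=1$. Since $\theta$ is holomorphic,
\[
\pl_w\pl_{\bar w}|\theta|^2=|\nabla_w\theta|^2-\langle[F_h,\theta],\theta\rangle\ge|[\theta,\theta^*]|^2-2|e||\theta|^2 .
\]
A normal nilpotent matrix is zero. By compactness of the unit sphere, it follows that $|[\theta,\theta^*]|\ge c|\theta|^2-C$ for matrices with bounded eigenvalues. Thus $u=|\theta|^2$ satisfies $\Delta u\ge cu^2-C$. For a large constant $M$, the function $M(1-|w|^2)^{-2}$ is a supersolution, so it bounds $u$. Hence $\theta$ and $F_h$ are bounded on smaller discs. In a Coulomb gauge \cite{U}, elliptic regularity for $\nabla_{\bar w}\theta=0$ and $F_h=e-[\theta,\theta^*]$ gives the remaining bounds.
\end{proof}

The second lemma is a form of Mochizuki's asymptotic orthogonality \cite{Mo2}. Here $O(R^{-\infty})$ refers to all covariant derivatives, on compact subsets of $D$.

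\begin{lem}\label{decouple}
Consider a sequence of triples on $D$ and numbers $R=R_i\to\infty$, with $e=O(R^{-\infty})$ and with the eigenvalues of $\theta$ bounded by $CR$. Suppose $W=W'\oplus W''$ is a $\theta$-invariant holomorphic splitting, and that at every point the two spectra are at distance at least $cR$. Let $h^\oplus$ be the orthogonal direct sum of $h|_{W'}$ and $h|_{W''}$. Then
\[
h^{-1}h^\oplus=1+O(R^{-\infty}).
\]
Consequently both summands have error $O(R^{-\infty})$. Moreover, there is an isometry $(W,h)\to(W,h^\oplus)$ that identifies the Chern connections and the Higgs fields up to $O(R^{-\infty})$.
\end{lem}

\begin{proof}
Lemma \ref{simpson} gives $|\nabla^k\theta|\le C_kR^{k+1}$ and $|\nabla^kF_h|\le C_kR^{k+2}$ on compact sets. Let $P$ be the projection onto $W'$ along $W''$, and let $s=P-P^*$. In the orthogonal splitting $W'\oplus W'^\perp$,
\[
\theta=\begin{pmatrix}\theta_1&\beta\\0&\theta_2\end{pmatrix},\qquad P=\begin{pmatrix}1&p\\0&0\end{pmatrix},\qquad s=\begin{pmatrix}0&p\\-p^*&0\end{pmatrix}.
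\]
The relation $[\theta,P]=0$ reads $\theta_1p-p\theta_2=\beta$, and the lower left block of $[\theta,s]$ is $p^*\theta_1-\theta_2p^*$. The linear maps $x\mapsto\theta_1x-x\theta_2$ and $x\mapsto x\theta_1-\theta_2x$ have norm at most $CR$ and eigenvalues of modulus at least $cR$. By Cramer's rule their inverses have norm at most $C/R$. Therefore
\begin{equation}\label{sylvester}
|P|\le C,\qquad|[\theta,s]|\ge cR|s| .
\end{equation}

The operator
\[
Ls=-(\nabla_w\nabla_{\bar w}+\nabla_{\bar w}\nabla_w)s+[\theta,[\theta^*,s]]+[\theta^*,[\theta,s]]
\]
commutes with taking adjoints. Since $\nabla_{\bar w}P=0$ and $[\theta,P]=0$, we have $LP=[e,P]$. Elliptic estimates at scale $1/R$ give $|\nabla^kP|\le C_kR^k$, so $Ls=O(R^{-\infty})$. By \eqref{sylvester},
\[
\pl_w\pl_{\bar w}|s|^2\ge|[\theta,s]|^2-|Ls||s|\ge cR^2|s|^2-O(R^{-\infty}).
\]
On a small square of fixed size about any point $w_0$, compare $|s|^2$ with a multiple of $\cosh(c'R\,{\rm Re}(w-w_0))+\cosh(c'R\im(w-w_0))$, for $c'$ small. The maximum principle gives $|s|^2\le Ce^{-c''R}+O(R^{-\infty})$. Elliptic estimates for $L$ at scale $1/R$ then give $s=O(R^{-\infty})$ with all derivatives. Finally,
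\[
h^{-1}h^\oplus=P^*P+(1-P^*)(1-P)=1+s(1-2P).
\]
The square root of this endomorphism, or its inverse, is the required isometry.
\end{proof}

We can now handle eigenvalues that separate at several different rates.

\begin{prop}\label{compact}
Let $(W_i,\theta_i,h_i)$ be triples on $D$ whose eigenvalues are holomorphic functions $\lambda_{i,1},\dots,\lambda_{i,n}$ with
\[
\sup_D|\lambda_{i,j}-\lambda_{i,l}|\le C\inf_D|\lambda_{i,j}-\lambda_{i,l}|.
\]
Put $R_i=1+\max_{j,l}\sup_D|\lambda_{i,j}-\lambda_{i,l}|$, and assume $R_i^N\nabla^ke_i\to0$ locally uniformly for all $k$ and $N$. Then, along a subsequence and on any smaller disc, there are a partition $\{1,\dots,n\}=\bigsqcup I_\alpha$, indices $j_\alpha\in I_\alpha$, and unitary frames in which
\[
B_i\to\bigoplus_\alpha B_\alpha,\qquad\theta_i-\bigoplus_\alpha\lambda_{i,j_\alpha}{\rm Id}\to\bigoplus_\alpha\theta_\alpha
\]
smoothly. Here $B_i$ is the form of the Chern connection. Each $(B_\alpha,\theta_\alpha)$ solves Hitchin's equations and has rank $|I_\alpha|$, and $\lambda_{i,j}-\lambda_{i,j_\alpha}$ is bounded for $j\in I_\alpha$.
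\end{prop}

\begin{proof}
We use induction on $n$. Subtract $\lambda_{i,1}{\rm Id}$ from $\theta_i$, so that all eigenvalues are bounded by $R_i$.

Suppose $R_i$ is bounded along a subsequence, as it is when $n=1$. Then Lemma \ref{simpson} bounds $\theta_i$, $F_{h_i}$ and all their covariant derivatives. So a subsequence converges smoothly in suitable unitary frames, and the limit has error zero. This is the claim, with a single block.

Otherwise $R_i\to\infty$. By the hypothesis on the differences, the set $\{\lambda_{i,j}(0)\}$ has diameter at least $cR_i$. So it can be divided into two nonempty groups at distance at least $cR_i/n$, and along a subsequence the division of indices is fixed. By the same hypothesis, the two groups stay at distance at least $c'R_i$ throughout $D$. Their generalized eigenspaces split $W_i$, and Lemma \ref{decouple} applies.

The two summands have errors $O(R_i^{-\infty})$, and their own values of $R_i$ are no larger. So the inductive hypothesis applies to each of them. In the resulting frames the direct sum connection is bounded in every $C^k$. The $O(R_i^{-\infty})$ discrepancy in Lemma \ref{decouple} therefore tends to zero smoothly.
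\end{proof}

\section{Bubbling and torus invariance}\label{bubbling}

We now show that $\Xi_i$ is almost invariant over any disc where $V_i$ is adapted. No bound on the curvature is assumed, apart from the Chern-Weil identity
\begin{equation}\label{energy}
\int_X|F_{\Xi_i}|^2_{\omega_{t_i}}dV_{\omega_{t_i}}=8\pi^2c_2 .
\end{equation}
We regard $\Xi_i$ as the Chern connection of a metric $H_i$ on $V_i$.

\begin{prop}\label{approx}
Suppose every $V_i$ is adapted over the disc $D=D_r$ of radius $r$, with the same $p_\alpha$ and $\delta$. Use the frames of Lemma \ref{frame}. Then for large $i$ there are invariant metrics $K_i$, solving \eqref{hitchineq} on $D_{r/2}$, such that $K_i^{-1}H_i=1+O(t_i^\infty)$ over $D_{r/2}$. Hence $\Xi_i$ is unitarily gauge equivalent there to the Chern connection of $K_i$ plus $O(t_i^\infty)$.
\end{prop}

\begin{proof}
We drop the index $i$. Norms are taken with respect to $\omega_t$ unless they refer to a single fiber, where we use the flat metric of area one.

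\medskip\noindent{\bf Step 1: an annulus with small energy.}
For $\rho\in[2r/3,3r/4]$ let $\cA_c=\{w:\big||w|-\rho\big|\le c\sqrt t\}$. The number of disjoint annuli of the form $\cA_4$ is of order $t^{-1/2}$. By \eqref{energy}, we can choose $\rho$ so that the energy over $\cA_4$ is at most $C\sqrt t$.

Uhlenbeck's $\varepsilon$-regularity theorem (\cite{U}, \cite[Chapter 2]{DK}) applies to an anti-self-dual connection with small energy on a ball of bounded geometry. It bounds all covariant derivatives of $F$ on the half ball by multiples of $\|F\|_{L^2}$. On balls of radius comparable to $t$ it gives
\begin{equation}\label{small}
t^{2+k}|\nabla^kF_H|\le C_kt^{1/4}\qquad\text{over }\cA_3 .
\end{equation}

\medskip\noindent{\bf Step 2: the fibers over the annulus.}
Let $h(w)=\int_{E_w}H\,dy^1dy^2$, which is the $L^2$ metric on $W_w$. We claim that in an $h(w)$-orthonormal basis, uniformly for $w\in\cA_3$,
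\begin{equation}\label{fiber}
\|H-1\|_{C^1(E_w)}\to0,\qquad|\Phi(w)|\le C .
\end{equation}
It suffices to prove this along a subsequence of any sequence of points $w_i\in\cA_3$.

By \eqref{small} and Uhlenbeck compactness, we may assume that $w_i\to w_\infty$ and that the restrictions to $E_{w_i}$ converge smoothly, in unitary frames, to a flat connection. The limit is a sum of flat line bundles, so we may take its operator $\nabla_Y$ to be $Y+Q$ with $Q$ constant and diagonal. The operators $\nabla_Y$ converge in norm as maps $L^2_{k+1}\to L^2_k$, for every $k$. So their resolvents converge away from the spectrum of the limit, and each eigenvalue of the limit is a limit of eigenvalues. After multiplying the frame by characters, each entry of $Q$ therefore lies within $\delta$ of some $p_\alpha$.

It follows that the projections $\Pi_{w_i}$ converge to the projection onto the constant sections. Applying them to the constant frame and orthonormalizing in $L^2$, we obtain $h$-orthonormal bases of $W_{w_i}$ that converge smoothly to a unitary frame. In these bases $H\to1$ smoothly and $\Phi\to Q$. This proves \eqref{fiber}.

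\medskip\noindent{\bf Step 3: invariance over the annulus.}
Let $v$ be $\pl/\pl y^1$ or $\pl/\pl y^2$, and put $s=H^{-1}v(H)$. By \eqref{fiber}, $s$ is bounded over $\cA_3$. We first prove a Poincar\'e inequality on the fibers there.

On the Fourier mode $\lambda\in\Lambda_w$, the operator $\nabla_Y$ acts on endomorphisms as $\lambda+{\rm ad}\,\Phi$. For $\lambda\ne0$ this has uniformly bounded inverse, by \eqref{gap} and \eqref{fiber}. So if $s_0$ is the mean of $s$ on $E_w$, then $\|s-s_0\|_{L^2}\le C\|\nabla_Ys\|_{L^2}$. Moreover $Hs=v(H)$ has mean zero, so
\[
|s_0|=\Big|\int_{E_w}(1-H)s\Big|=o(1)\|s\|_{L^2}.
\]
Since $|Y|_{\omega_t}\le Ct$, we conclude that for large $i$
\begin{equation}\label{poincare}
\int_{E_w}|s|^2\,dy^1dy^2\le Ct^2\int_{E_w}|\nabla s|^2_{\omega_t}\,dy^1dy^2 .
\end{equation}

Translations act holomorphically on $V$. Differentiating $F_H\wedge\omega_t=0$ along $v$ therefore gives
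\[
\bar\pl\pl_Hs\wedge\omega_t=-F_H\wedge\mathcal L_v\omega_t .
\]
By Proposition \ref{metric}, $\mathcal L_v\omega_t=O(t^\infty)$. The K\"ahler identities, the HYM equation and \eqref{small} then give $|\nabla^*\nabla s|=O(t^\infty)$ over $\cA_3$.

Let $\phi(w)$ be a cutoff function supported in $\cA_3$. The volume form is comparable to $t^2$ times the product measure in $(w,y)$. So \eqref{poincare} and integration by parts yield
\[
\int\phi^2|s|^2\le Ct^2\int\phi^2|\nabla s|^2\le Ct^2\int|d\phi|^2|s|^2+O(t^\infty).
\]
Apply this to $N$ nested cutoffs between $\cA_3$ and $\cA_2$, with $|d\phi|\le CNt^{-1/2}$. Each application gains a factor $C_Nt$. Hence $\int|s|^2=O(t^\infty)$ over $\cA_2$. The mean value inequality for $|s|^2$, on balls of radius comparable to $t$, gives $\sup|s|=O(t^\infty)$ over $\cA_1$. Integrating along the fibers, we obtain
\begin{equation}\label{boundary}
|h^{-1}H-1|=O(t^\infty)\qquad\text{over }\{|w|=\rho\}.
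\end{equation}

\medskip\noindent{\bf Step 4: filling in the disc.}
Donaldson \cite[Theorem 1]{Do} proved that on a compact K\"ahler manifold with nonempty boundary, any metric on the boundary restriction of a holomorphic bundle extends uniquely to a metric with vanishing mean curvature. Let $K$ be this extension of $h$ over $\bar D_\rho$, for the metric $\hat\omega_t$. By uniqueness $K$ is invariant, so it solves \eqref{hitchineq}. The eigenvalues of $\theta$ are $O(1/t)$. Lemma \ref{simpson} with $R=1/t$, together with \eqref{components}, gives
\begin{equation}\label{FK}
|F_K|\le Ct^{-2}\qquad\text{over }\{|w|\le\rho-\tfrac12\sqrt t\}.
\end{equation}
By $\varepsilon$-regularity on small balls, $|\nabla^kF_K|\le C_kt^{-2-k}$ over $\{|w|\le\rho-\sqrt t\}$. Here $F_K$ is the full curvature on $X_{D_\rho}$.

We control $F_H$ only near the boundary, and $F_K$ only away from it. To use both bounds, choose a function $0\le\psi(w)\le1$ equal to $1$ for $|w|\le\rho-2\sqrt t$ and to $0$ for $|w|\ge\rho-\sqrt t$. Consider the Hermitian form
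\[
\omega'=\psi\,\omega_t+(1-\psi)\,\hat\omega_t .
\]
The trace $\Lambda_{\omega'}F_H$ vanishes where $\psi=1$, and it is $O(t^\infty)$ elsewhere by \eqref{small} and Proposition \ref{metric}. Likewise $\Lambda_{\omega'}F_K$ vanishes where $\psi=0$, and it is $O(t^\infty)$ elsewhere by \eqref{FK}.

Now let
\[
\ell=\log\frac{\Tr(K^{-1}H)+\Tr(H^{-1}K)}{2n}\ge0 .
\]
Up to a constant, $\ell$ is the logarithm of the squared norm of the holomorphic section $({\rm Id},{\rm Id})$ of ${\rm Hom}((V,K),(V,H))\oplus{\rm Hom}((V,H),(V,K))$. So the usual pointwise inequality, which does not require $\omega'$ to be closed, gives
\[
\Lambda_{\omega'}\I\pl\bar\pl\ell\ge-C\big(|\Lambda_{\omega'}F_H|_H+|\Lambda_{\omega'}F_K|_K\big)\ge-O(t^\infty).
\]
Also $\Lambda_{\omega'}\I\pl\bar\pl|w|^2\ge c>0$. By the maximum principle and \eqref{boundary}, $\sup\ell=O(t^\infty)$. Thus $u=K^{-1}H$ satisfies $\sup|u-1|=O(t^\infty)$ over $\bar D_\rho$.

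\medskip\noindent{\bf Step 5: derivatives.}
This is the interior estimate of Bando-Siu \cite{BS}, which is short in our situation. Work on a ball of small fixed radius for $t^{-2}\omega_t$, centered over $D_{r/2}$, in a gauge where the connection of $K$ is bounded in every $C^k$. The equation $\Lambda_{\omega_t}\bar\pl(u^{-1}\pl_Ku)=-\Lambda_{\omega_t}F_K$ has the form
\[
\nabla^*\nabla u=\nabla u*u^{-1}*\nabla u+u*F_K .
\]
Suppose $|\nabla u|$ times the distance to the boundary of the ball were unbounded along the sequence. Rescaling about a maximum point gives solutions with $|\nabla u|\le2$ on a unit ball and $|\nabla u|=1$ at its center. These are bounded in $C^{1,1/2}$ on the half ball and converge uniformly to $1$, a contradiction.

So $\nabla u$ is bounded on smaller balls, and elliptic regularity bounds all higher derivatives. Interpolating with the $C^0$ estimate of Step 4 gives $u=1+O(t^\infty)$. The isometry $u^{1/2}:(V,H)\to(V,K)$ gives the last assertion.
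\end{proof}

\section{Convergence}\label{convergence}

We now assemble the proofs. An unstable bundle of degree zero on $E$ has a subbundle of positive degree. So by the Chern-Weil formula, any compatible unitary connection on it satisfies
\begin{equation}\label{unstable}
\|F\|_{L^1(E)}\ge c(n)>0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Over a disc as in Proposition \ref{metric}, the identity \eqref{energy} gives $\int_D\|F_{\Xi_i|_{E_w}}\|^2_{L^2(E_w)}\le Ct_i^2$. By \eqref{unstable}, $V_i$ is semi-stable on some smooth fiber for large $i$. Corollary \ref{count} then gives the first assertion.

Fix $x\notin Z$ and an arbitrary subsequence. A small disc $D$ about $x$ misses $Z(V_i)$ for large $i$. Apply Proposition \ref{harnack}, and let the $p_\alpha$ be the distinct values among the $q_j(0)$. After shrinking $D$, the $V_i$ are adapted for large $i$, and the matrices $\Phi_i$ of Lemma \ref{frame} have eigenvalues $q_{i,j}$.

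Proposition \ref{approx} provides solutions of \eqref{hitchineq} with $\theta_i=\Phi_i/\epsilon_i$. By \eqref{harn}, Proposition \ref{compact} applies to them with $\lambda_{i,j}=q_{i,j}/\epsilon_i$ and $e_i=0$. So along a further subsequence and over a smaller disc, there are unitary frames in which
\[
\Xi_i=d+B_i+A(\Phi_i)+O(t_i^\infty),\qquad\Phi_i=\bigoplus_\alpha q_{i,j_\alpha}{\rm Id}+\epsilon_i\theta_i' ,
\]
where $B_i\to\bigoplus B_\alpha$ and $\theta_i'\to\bigoplus\theta_\alpha$ smoothly. Since $\epsilon_i\to0$,
\begin{equation}\label{local}
\Xi_i\to\bigoplus_\alpha\big(d+B_\alpha+A(q_{j_\alpha}){\rm Id}\big)
\end{equation}
smoothly. Also $q_j=q_{j_\alpha}$ for $j\in I_\alpha$, because $q_{i,j}-q_{i,j_\alpha}=O(t_i)$. By \eqref{components} and \eqref{hitchineq},
\[
F_{\Xi_i}(\bar Y,Y)=-\epsilon_i^2F_{K_i}(\pl_w,\pl_{\bar w})+O(t_i^\infty)=O(t_i^2).
\]

Thus near every point $x\notin Z$, every subsequence has a further subsequence satisfying the bounds in (1). If these bounds failed over a compact set, they would fail along a sequence of points converging to some such $x$. This proves (1).

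By (1) and Uhlenbeck compactness on an exhaustion \cite[Section 4.4]{DK}, a subsequence converges smoothly modulo gauge on $X\setminus\pi^{-1}(Z)$. Near each point its limit is gauge equivalent to the limit in \eqref{local}, taken along a further subsequence. This proves (2) and (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
Part (1) follows from \eqref{unstable}.

Suppose $V|_E$ is semi-stable. Let the $p_\alpha$ be lifts of the distinct spectral points, with multiplicities $\nu_\alpha\le\nu$. By Lemma \ref{cover}, $V$ is adapted over a small disc about $x$. Apply Proposition \ref{approx}. Then apply Lemma \ref{decouple} at most $n-1$ times, with $R=1/t$, to separate the eigenvalues near different $p_\alpha$. Up to $O(t^\infty)$, this replaces $\Phi$ by an orthogonal direct sum of blocks $\Phi_\alpha$ of rank $\nu_\alpha$, where each $\Phi_\alpha/\epsilon$ has error $O(t^\infty)$.

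Put $M_\alpha=\Phi_\alpha-p_\alpha$, so that $M_\alpha(0)$ is nilpotent. In a unitary frame on $E$,
\begin{equation}\label{restricted}
\begin{aligned}
\Xi_i|_E&=A_0+\bigoplus_\alpha A(M_\alpha(0))+O(t^\infty),\\
F_{\Xi_i}(\bar Y,Y)&=\bigoplus_\alpha[M_\alpha(0),M_\alpha(0)^*]+O(t^\infty).
\end{aligned}
\end{equation}
So for (2) it is enough to prove $|M_\alpha(0)|\le Ct^\gamma$.

The characteristic polynomial of $M_\alpha(w)$ is independent of $i$, and its lower coefficients vanish at $w=0$. Its roots are therefore $O(|w|^{1/\nu})$. On the disc of radius $\rho=t^{\nu/(\nu+1)}$, the eigenvalues of $M_\alpha/\epsilon$ are $O(\rho^{1/\nu}/t)=O(1/\rho)$. Lemma \ref{simpson} with $R=1/\rho$ gives
\begin{equation}\label{rate}
|M_\alpha(0)|\le Ct^{\frac1{\nu+1}},\qquad|\nabla_wM_\alpha(0)|\le Ct^{-\frac{\nu-1}{\nu+1}} .
\end{equation}
If $x\notin Z(V)$, then $\Phi_\alpha$ has a single holomorphic eigenvalue $q_\alpha(w)$. Lemma \ref{simpson}, applied to $(\Phi_\alpha-q_\alpha)/\epsilon$ on a disc of fixed size, gives $|M_\alpha(0)|\le Ct$. If $\nu=1$, then $M_\alpha(0)=0$. This proves (2).

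For (3), take the block belonging to the given point, so that $\nu_\alpha=\nu$. Near that point $\Sigma(V)$ is the divisor of $\det(q-\Phi_\alpha(w))$, since the two divisors agree on every nearby fiber. The $q$-derivative of this function vanishes at the point. So smoothness means that $\pl_w\det M_\alpha(0)$ is nonzero, and this number is independent of $i$. On the other hand,
\[
|\pl_w\det M_\alpha|\le C|M_\alpha|^{\nu-1}|\nabla_wM_\alpha| .
\]
With \eqref{rate} this gives $|M_\alpha(0)|\ge ct^{1/(\nu+1)}$. Nilpotent matrices satisfy $|[M,M^*]|\ge c|M|^2$, so \eqref{restricted} gives the lower bound on the fiber curvature. By \eqref{hitchineq}, $|F_{\Xi_i}(\pl_w,\pl_{\bar w})|\ge ct^{-2\nu/(\nu+1)}$ along $E$.
\end{proof}

We finish with the two examples mentioned in the introduction.

\begin{ex}\label{tangent}
The Levi-Civita connection of $\omega_t$ is a HYM $SU(2)$ connection on $V=T^{1,0}X$. The frame $e_1=\pl_w$ (at fixed $y$), $e_2=\pl/\pl z$ satisfies \eqref{normalform}, with
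\[
\Phi e_1=\frac{\tau'}{2\pi\I}\,e_2,\qquad\Phi e_2=0 .
\]
Both spectral points are zero on every smooth fiber. So the spectral cover is non-reduced, and $Z(V)$ is empty. For $\hat\omega_t$ the frame is orthogonal, with $|e_2|/|e_1|=t/(\sqrt{a_t}\im\tau)$. Hence $|\theta|=|\tau'|/(2\im\tau)$, independently of $t$. By Proposition \ref{metric}, wherever $\tau'\ne0$ the fiber curvature has size exactly of order $t^2$, and the limiting connection $B$ is not flat.
\end{ex}

\begin{ex}\label{YM}
Let $\beta_t$ be the $\omega_t$-harmonic representative of $c_1(\pi^*\cO(1))$. Then $\beta_t\wedge\omega_t=b_t\omega_t^2$, where the constants $b_t=t^2/[\omega_t]^2$ have a positive limit. Since $[\beta_t]^2=0$, we have $\|\beta_t\|_{L^2}^2=2\|\beta_t^+\|^2_{L^2}=O(t^2)$.

Let $\phi\ge0$ be a nonzero bump function on a disc $D$ as in Proposition \ref{metric}. Then $\int\phi\,\beta_t\wedge\omega_t\ge ct^2$. The form $\beta_t$ integrates to zero on each fiber, so the base part of $\hat\omega_t$ does not contribute to this integral. Hence $\int\phi\,\beta_t\wedge dy^1\wedge dy^2\ge c'$, and $\sup_{X_D}|\beta_t|_{\omega_X}\ge c''$ for small $t$.

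Now choose integers $N_i$ comparable to $t_i^{-1/2}$. The bundles $\pi^*\cO(N_i)\oplus\pi^*\cO(-N_i)$ have $c_2=0$, so they are trivial as smooth $SU(2)$ bundles. They carry Yang-Mills connections with curvature $-2\pi\I N_i\,{\rm diag}\{\beta_{t_i},-\beta_{t_i}\}$. The energy is $O(t_i)$, but along every subsequence the curvature is unbounded over every disc in the base.
\end{ex}

\end{document}
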